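\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{examples}[theorem]{Examples}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Pone}{\mathcal{P}_1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Large Deviations for Bi-invariant Random Matrices]{Large Deviations for the Eigenvalues of Bi-invariant Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

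\begin{abstract}
We prove a large deviation principle of speed $n^2$ for the empirical eigenvalue measure of real and complex random matrices with prescribed singular values and Haar distributed singular vectors. We extend it to products of such matrices and to the Feinberg--Zee ensembles, whose potential need not be Gaussian or convex. The rate function consists of the logarithmic energy and a functional of the eigenvalue moduli, which we express through the limit of the Harish-Chandra--Itzykson--Zuber integral. The proof rests on the relation between singular values and eigenvalues given by the Harish transform. For real matrices we establish a version of this relation which is exact on the exponential scale $n^2$.
\end{abstract}

\maketitle

\begin{small}
\tableofcontents
\end{small}

\section{Introduction}

For a Hermitian matrix model with a general potential, the probability of an atypical spectrum has been understood since the work of Ben Arous and Guionnet~\cite{BAG}. Much less is known for non-normal matrices. For the real ($\beta=1$) and complex ($\beta=2$) Ginibre ensembles, the empirical eigenvalue measure satisfies a large deviation principle with speed $\beta n^2/2$ and rate function
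\begin{equation}\label{eq:ginibre}
\int |z|^2\,d\mu(z)-\Sigma(\mu)-\frac34,\qquad \Sigma(\mu):=\iint\log|z-z'|\,d\mu(z)\,d\mu(z'),
\end{equation}
see Refs.~\cite{BAZ,HP}. There are similar theorems for Haar unitary matrices~\cite{HP} and their truncations~\cite{PR}. In all these cases the eigenvalues form an explicit Coulomb gas.

The natural non-Gaussian counterparts are the \emph{bi-invariant} ensembles, whose law does not change under left and right multiplication by orthogonal or unitary matrices. The two basic examples are
\begin{equation}\label{eq:model}
g=k_1\,\diag(e^{b_1/2},\ldots,e^{b_n/2})\,k_2
\end{equation}
with fixed $b\in\R^n$ and independent Haar distributed $k_1,k_2$, and the \emph{Feinberg--Zee ensemble}~\cite{FZ}
\begin{equation}\label{eq:FZ}
d\PP_V(g)\propto\exp\Big(-\frac{\beta n}{2}\tr V(g^*g)\Big)\,dg .
\end{equation}
Their typical spectrum is described by the single ring theorem of Guionnet, Krishnapur and Zeitouni~\cite{GKZ}. Its hypotheses were relaxed in Refs.~\cite{RV,BD}, a local law was proved in Ref.~\cite{BES}, and fluctuations of analytic statistics were found in Ref.~\cite{BGR}. To our knowledge, no large deviation principle for the eigenvalues was known for general $b$ or general $V$. Two standard tools fail here. The eigenvalue measure is not continuous in the matrix uniformly in $n$, so it cannot be reached by the contraction principle. Hermitization requires discarding the event that a shifted matrix has a tiny singular value, and this event is far too likely on the scale $n^2$.

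We prove the large deviation principle for both models, real and complex. For the model~\eqref{eq:model} the rate function is
\begin{equation}\label{eq:introrate}
I_\nu(\mu)=J_\nu(x_\mu)-\Sigma(\mu)+\frac12\iint\log\frac{e^s-e^t}{s-t}\,d\nu(s)\,d\nu(t),
\end{equation}
see Theorem~\ref{thm:main}. Here $\nu$ is the limiting distribution of the $b_j$, $x_\mu$ is the quantile function of $\log|z|^2$ under $\mu$, and $J_\nu$ is the Legendre transform of the limiting spherical integral of Guionnet and Zeitouni~\cite{GZ}. No regularity of $\nu$ is required. Products are treated in Corollary~\ref{cor:products}. The ensembles~\eqref{eq:FZ} are treated in Theorem~\ref{thm:FZ}, which covers every non-constant polynomial $V$ with positive leading coefficient.

The key idea is due to Kieburg and K\"osters~\cite{KK}. They observed that the eigenvalue density of a complex bi-invariant matrix is a squared Vandermonde determinant times a Harish transform, and they computed this transform from the singular values by the Gelfand--Na\u{\i}mark formula. In logarithmic variables the Harish transform of the model~\eqref{eq:model} is a multiple of the law of the diagonal of $k\diag(b)k^*$. The large deviations of this diagonal were found by Belinschi, Guionnet and Huang~\cite{BGH}. For complex matrices and bounded $b$, Eq.~\eqref{eq:introrate} comes from joining these two results.

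Two further ingredients are needed in general. For real matrices there is no Gelfand--Na\u{\i}mark formula, and we show in Lemma~\ref{lem:GN} that it still holds up to a factor $\exp(O(n^{5/3}))$. For the ensembles~\eqref{eq:FZ}, a vanishing fraction of very small singular values costs nothing on the scale $n^2$ but changes the set of possible spectra. This effect has to be included in the rate function.

We also use ideas from other works. Counting invariant flags goes back to Dedieu and Shub~\cite{DS}, see Refs.~\cite{Ed,ACSS} for real matrices. The description of spherical functions by the spectra of matrix corners is classical, see Ref.~\cite{Ne}. Related asymptotics for Jack polynomials were obtained by a different method in Ref.~\cite{GH}.

In Section~\ref{sec:prelim} we fix the notation, state the cited results and prove the estimates for the Harish transform. Section~\ref{sec:main} contains the large deviation principles. In Section~\ref{sec:ring} we identify the zero of the rate function~\eqref{eq:introrate}, and in Section~\ref{sec:concl} we list some remaining questions.

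\section{Preliminaries}\label{sec:prelim}

After introducing the notation in Subsection~\ref{sub:notation}, we discuss the logarithmic energy in Subsection~\ref{sub:energy} and spherical integrals in Subsection~\ref{sub:spherical}. These correspond to the angles and the moduli of the eigenvalues. The Harish transform, which connects them, is the subject of Subsection~\ref{sub:harish}.

\subsection{Matrices \& Spaces of Measures}\label{sub:notation}

For $\beta=1$ all matrices are real and $K=K_n={\rm O}(n)$. For $\beta=2$ they are complex and $K=K_n={\rm U}(n)$. The speed is
\[
s_n:=\beta n^2/2 .
\]
We write $L(v)=n^{-1}\sum_j\delta_{v_j}$ and $\Delta(v)=\prod_{i<j}|v_i-v_j|$. A vector $v\in\R^n$ also stands for a diagonal matrix, and for the step function on $(0,1)$ with value $v_j$ on the cell $((j-1)/n,j/n]$. Thus $\|v\|_1=n^{-1}\sum_j|v_j|$. The spaces $L^1$ and $L^\infty$ refer to $(0,1)$.

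With an invertible matrix $g$ we associate its eigenvalues $z$, the measure $\mu_g=L(z)$, and the logarithms $b$ of the eigenvalues of $g^*g$. We factorize $g=kT$, where $k\in K$ and $T$ is upper triangular with positive diagonal $r$, and we put $x=\log r^2$. The law of the matrix~\eqref{eq:model} is denoted by $\PP_b$. Every bi-invariant law on invertible matrices is a mixture of the $\PP_b$.

Let $\Pone$ be the set of probability measures $m$ on $\R$ with finite first moment. It carries the metric $W_1(m,m')=\|Q_m-Q_{m'}\|_1$, where $Q_m$ is the non-decreasing quantile function. We write $u\prec v$ if $\sum_j f(u_j)\le\sum_j f(v_j)$ for all convex $f$. Weyl's inequalities, applied to $g$ and to $T$, give
\begin{equation}\label{eq:weyl}
\log|z|^2\prec b,\qquad x\prec b .
\end{equation}
If $L(b^{(n)})$ converges in $\Pone$, the measures $L(u)$ with $u\prec b^{(n)}$ are uniformly integrable. Hence they lie in one compact subset of $\Pone$.

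Let $\MM$ be the set of probability measures on $\C$, required to be invariant under complex conjugation if $\beta=1$. It carries the weak topology, with the bounded Lipschitz metric $\dist$. For $\mu\in\MM$ we denote by $|\mu|$ the law of $|z|$, and by $x_\mu:(0,1)\to[-\infty,\infty)$ the non-decreasing quantile function of $\log|z|^2$.

By~\cite[Theorem 4.1.11 and Lemma 1.2.18]{DZ}, the measures $\mu_g$ satisfy the large deviation principle with speed $s_n$ and good rate function $I$ provided that they are exponentially tight and that
\begin{align}
\limsup_{n\to\infty} s_n^{-1}\log\PP(\dist(\mu_g,\mu)<\delta_n)&\le-I(\mu),\label{eq:UB}\\
\liminf_{n\to\infty} s_n^{-1}\log\PP(\mu_g\in U)&\ge-I(\mu)\label{eq:LB}
\end{align}
for all $\mu\in\MM$, all sequences $\delta_n\to0$ and all open sets $U\ni\mu$.

\subsection{Logarithmic Energy}\label{sub:energy}

If $\int\log_+|z|\,d\mu<\infty$, then $\Sigma(\mu)\in[-\infty,\infty)$ is well defined. For $z=e^{s/2+i\phi}$ and $z'=e^{s'/2+i\phi'}$ we have
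\begin{equation}\label{eq:kernel}
\log|z-z'|=\tfrac12\max(s,s')+\log\big|1-e^{-|s-s'|/2+i(\phi-\phi')}\big| .
\end{equation}
Expanding the last term gives, for $x_\mu\in L^1$,
\begin{equation}\label{eq:angular}
\begin{split}
\Sigma(\mu)&=\int_0^1t\,x_\mu(t)\,dt-\mathcal A(\mu),\\
\mathcal A(\mu)&:=\sum_{l\ge1}\frac1l\iint e^{-l|s-s'|/2}e^{il(\phi-\phi')}\,d\mu\,d\mu .
\end{split}
\end{equation}
To justify the expansion, insert a factor $\varrho<1$ and let $\varrho\uparrow1$, using $\sqrt\varrho\,|1-w|\le|1-\varrho w|\le2$ for $|w|\le1$. The Fourier transform of $e^{-l|s|/2}$ is strictly positive. Therefore each term of $\mathcal A(\mu)$ is non-negative, and $\mathcal A(\mu)=0$ exactly when $\mu$ is rotation invariant.

\begin{lemma}[Smoothing of the Angles]\label{lem:smooth}
Let $\mu\in\MM$ with $x_\mu\in L^1$, and let $U\ni\mu$ be open. There is a measurable and uniformly bounded family $(\rho_t)_{0<t<1}$ of probability densities on the circle, even if $\beta=1$, with the following properties. For $y\in L^1$ let $\mu[y]$ be the law of $e^{y(t)/2+i\phi}$ under $\rho_t(\phi)\,d\phi\,dt$. Then $\mu[x_\mu]\in U$ and $\Sigma(\mu[x_\mu])\ge\Sigma(\mu)$. Moreover $\mu[y]$ and $\Sigma(\mu[y])$ depend continuously on $y\in L^1$.
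\end{lemma}

\begin{proof}
Write $\mu$ as the law of $e^{x_\mu(t)/2+i\phi}$ under $\pi_t(d\phi)\,dt$, with $\pi_t$ even if $\beta=1$. Let $\rho_t$ be the convolution of $\pi_t$ with the uniform density on a short symmetric arc. If the arc is short enough, $\mu[x_\mu]\in U$. The convolution multiplies each term of $\mathcal A(\mu)$ by a number in $[0,1]$, so it does not decrease $\Sigma$.

As an element of $L^1(d\phi)$, the last term of Eq.~\eqref{eq:kernel} is a bounded and uniformly continuous function of $|s-s'|$. Since the $\rho_t$ are bounded, the continuity of $\Sigma(\mu[y])$ follows. That of $\mu[y]$ is clear.
\end{proof}

The constant in Eq.~\eqref{eq:introrate} will be denoted by
\begin{equation}\label{eq:c}
c(\nu):=\frac12\iint\log\frac{e^s-e^t}{s-t}\,d\nu(s)\,d\nu(t),\qquad\nu\in\Pone .
\end{equation}

\begin{remark}[Continuity of $c$]\label{rem:c}
Suppose that $\nu_n\to\nu$ weakly, that $\int|s|\,d\nu_n$ is bounded, and that $s_+$ is uniformly integrable under the $\nu_n$. Then $c(\nu_n)\to c(\nu)$. Indeed, the integrand is continuous and differs from $\max(s,t)$ by at most $\log(1+|s-t|)$, and the negative part of $\max(s,t)$ is at most $\sqrt{|st|}$. So the integrand is uniformly integrable.
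\end{remark}

\subsection{Spherical Integrals}\label{sub:spherical}

For $b\in\R^n$ and a Haar distributed $k\in K$, let
\[
\xi:=\diag(kbk^*)\in\R^n
\]
be the vector of diagonal entries. It is exchangeable. It is also the image of $b$ under the doubly stochastic matrix $(|k_{ij}|^2)$. Hence $\xi\prec b$, and for fixed $k$ the map $b\mapsto\xi$ is monotone and contracts $\|\cdot\|_1$. We rely on the following two published results.

\begin{theorem}[Guionnet--Zeitouni \cite{GZ}, Belinschi--Guionnet--Huang \cite{BGH}]\label{thm:cited}
Let $b=b^{(n)}\in\R^n$ be uniformly bounded with $L(b)\to\nu$ weakly.
\begin{enumerate}[(a)]
\item If $\theta^{(n)}\in\R^n$ is uniformly bounded and $L(\theta^{(n)})$ converges to the law of $\theta\in L^\infty$, then the limit
\[
\Lambda(\theta,\nu):=\lim_{n\to\infty}s_n^{-1}\log\E\exp\Big(\frac{\beta n}2\sum_j\theta^{(n)}_j\xi_j\Big)
\]
exists. It depends only on $\nu$ and the law of $\theta$, and not on $\beta\in\{1,2\}$.
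\item The measures $L(\xi)$ satisfy the large deviation principle with speed $s_n$ and good rate function $m\mapsto J_\nu(Q_m)$, where
\begin{equation}\label{eq:J}
J_\nu(y):=\sup_{\theta\in L^\infty}\Big\{\int_0^1\theta y\,dt-\Lambda(\theta,\nu)\Big\},\qquad y\in L^1 .
\end{equation}
\end{enumerate}
\end{theorem}

In Ref.~\cite{BGH} the supremum runs over integrable quantile functions. Rearrangement and truncation show that this gives the same value.

The expression under the limit in (a) is Lipschitz in $b$ for $\|\cdot\|_1$, with constant $\|\theta^{(n)}\|_\infty$. So (a) extends to all sequences with $L(b)\to\nu$ in $\Pone$, and
\begin{equation}\label{eq:lip}
|\Lambda(\theta,\nu)-\Lambda(\theta,\nu')|\le\|\theta\|_\infty W_1(\nu,\nu') .
\end{equation}
We define $J_\nu$ by Eq.~\eqref{eq:J} for every $\nu\in\Pone$. It is non-negative, convex and lower semicontinuous on $L^1$, and it depends only on the law of $y$.

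\begin{lemma}[Diagonal Entries for Unbounded Spectra]\label{lem:diag}
Let $L(b)\to\nu$ in $\Pone$.
\begin{enumerate}[(a)]
\item Let $\bar\xi\prec\xi$ be random vectors, let $C_n\subset\Pone$ be measurable, and let $C$ be the set of all limit points of sequences $m_n\in C_n$. Then
\[
\limsup s_n^{-1}\log\PP(L(\bar\xi)\in C_n)\le-\inf_{m\in C}J_\nu(Q_m).
\]
\item The convex conjugate of $J_\nu$ is $\Lambda(\cdot,\nu)$.
\item For $y\in L^1$ and $\delta>0$ we have $\liminf s_n^{-1}\log\PP(\|\xi-y\|_1<\delta)\ge-J_\nu(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta\in L^\infty$ be non-decreasing, with cell averages $\theta_j$. Then
\[
\int\theta\,Q_{L(\bar\xi)}\le\int\theta\,Q_{L(\xi)}=\max_\pi\frac1n\sum_j\theta_j\xi_{\pi(j)},
\]
where $\pi$ runs over the permutations. By exchangeability and $\log n!=o(s_n)$,
\begin{equation}\label{eq:sorted}
s_n^{-1}\log\E\exp\Big(s_n\int\theta\,Q_{L(\xi)}\Big)\longrightarrow\Lambda(\theta,\nu).
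\end{equation}
Chebyshev's inequality gives the upper bound $-J_\nu(Q_m)$ for shrinking balls around any $m$. If $m\notin C$, a small ball around $m$ misses $C_n$ for large $n$. Since $L(\bar\xi)$ stays in a compact set, (a) follows by taking a finite cover. The upper bound in Varadhan's lemma and Eq.~\eqref{eq:sorted} now give $\Lambda(\cdot,\nu)\le J_\nu^*$. The reverse inequality follows from Eq.~\eqref{eq:J}, and this proves (b).

For (c), clip the entries of $b$ to an interval $[-R,R]$. This gives vectors $b'$ with a limit law $\nu'$. We choose $R$ such that $W_1(\nu,\nu')<\delta$ and $\|b-b'\|_1<\delta$ for large $n$. The function $F(y)=\inf\{J_{\nu'}(y'):\|y'-y\|_1\le\delta\}$ is convex and non-negative. By (b) and Eq.~\eqref{eq:lip},
\[
F^*(\theta)=\Lambda(\theta,\nu')+\delta\|\theta\|_\infty\ge\Lambda(\theta,\nu).
\]
Thus the lower semicontinuous envelope $F^{**}$ of $F$ is at most $J_\nu$. So there is $y'$ with $\|y'-y\|_1\le2\delta$ and $J_{\nu'}(y')\le J_\nu(y)+\delta$.

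By Theorem~\ref{thm:cited}(b), with probability at least $\exp(-s_n(J_{\nu'}(y')+o(1)))$ some permutation of $\diag(kb'k^*)$ lies within $\delta$ of $y'$. Exchangeability removes the permutation at the cost of a factor $n!$. This proves (c) with radius $4\delta$ and an error $\delta$, and $\delta$ was arbitrary.
\end{proof}

\subsection{Harish Transform}\label{sub:harish}

For a bi-invariant random matrix $g=kT$ we define a measure $\HH$ on triangular matrices by
\begin{equation}\label{eq:H}
\int F\,d\HH:=\E\Big[F(T)\prod_{j=1}^nr_j^{-\beta(n-j)}\Big].
\end{equation}
If $g$ has a density $f$, the Jacobian of the QR decomposition gives
\begin{equation}\label{eq:Hdens}
d\HH(T)={\rm const}\cdot f(T)\prod_jr_j^{\beta-1}\,dT .
\end{equation}
Up to normalization, the marginal of $\HH$ on the diagonal is therefore the Harish transform used in Ref.~\cite{KK}. We write $\HH_b$ and $\HH_V$ for the measures belonging to $\PP_b$ and $\PP_V$.

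A \emph{block type} is a composition $d=(d_1,d_2,\ldots)$ of $n$, with parts in $\{1,2\}$ if $\beta=1$ and with all parts equal to $1$ if $\beta=2$. There are at most $2^n$ block types. Given $d$, we use the following notation.
\begin{itemize}
\item $\bar v$ is the vector obtained by averaging $v\in\R^n$ over each block, so that $\bar v\prec v$.
\item $T_i$ are the diagonal blocks of $T$, and $B_i=\kappa_iT_i$ with independent Haar distributed $\kappa_i\in K_{d_i}$.
\item $\zeta\in\C^n$ lists the eigenvalues of the $B_i$.
\item $\mathcal N$ is the event that all $B_i$ of size two have non-real eigenvalues. On $\mathcal N$ we have $\log|\zeta|^2=\bar x$.
\item $D=\prod|\zeta_j-\zeta_l|^\beta$, where the product is over the pairs $j<l$ in different blocks.
\item $\omega=\prod r_j$, where the product is over the first indices of the blocks of size two.
\end{itemize}

\begin{lemma}[From $\HH$ to the Eigenvalues]\label{lem:flags}
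For $b\in\R^n$ and a Borel set $A\subset\MM$ put
\[
\mathcal E_d(A):=\int\omega\,\E_\kappa\big[D\,1_{\mathcal N}\,1_{\{L(\zeta)\in A\}}\big]\,d\HH_b .
\]
Then $\ \frac1{n!}\max_d\mathcal E_d(A)\le\PP_b(\mu_g\in A)\le\sum_d\mathcal E_d(A)$.
\end{lemma}

\begin{proof}
First replace $\PP_b$ by a law with a bi-invariant density $f$. Let $S$ run over the invertible block upper triangular matrices of type $d$, with diagonal blocks $B_i$. Let $k$ run over representatives of the flag manifold $K/\prod_iK_{d_i}$. The map $(k,S)\mapsto kS$ is a bijection onto the invertible matrices. The preimages of $g$ under $(k,S)\mapsto kSk^*$ correspond to the $g$-invariant flags of type $d$.

Parametrize the tangent space of the flag manifold by the lower blocks $X_{ji}$, $j>i$. Modulo block upper triangular matrices, the two differentials are triangular. Their diagonal parts are $X_{ji}\mapsto X_{ji}B_i$ and $X_{ji}\mapsto X_{ji}B_i-B_jX_{ji}$. So the two Jacobians are, up to the same constant,
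\[
\prod_{i<j}|\det B_i|^{\beta d_j}\qquad\text{and}\qquad D .
\]
We have $f(kS)=f(kSk^*)$. With a uniformly chosen representative $k$, the matrix $S$ in the first decomposition is distributed as $\diag(\kappa_i)\,T$, and the first Jacobian equals $\omega^{-1}\prod_jr_j^{\beta(n-j)}$.

By the area formula, $\mathcal E_d(A)$ is thus the expectation of $1_{\{\mu_g\in A\}}$ times the number of invariant flags of type $d$ whose two-dimensional quotients have non-real spectrum. Almost surely $g$ has simple eigenvalues. Then this number is at most $n!$, and it is positive for at least one $d$. This proves both inequalities when there is a density.

Now approximate $\PP_b$ by such laws, and integrate both sides against a bounded continuous non-negative function on $\MM$. The integrands are continuous in $g$, because for fixed $T$ a block $\kappa_iT_i$ has a double eigenvalue with probability zero. Hence the inequalities pass to the limit.
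\end{proof}

For $\beta=2$ the next lemma is an identity, equivalent to the Gelfand--Na\u{\i}mark formula. Its point is that it survives for $\beta=1$.

\begin{lemma}[From the Singular Values to $\HH$]\label{lem:GN}
For $b\in\R^n$ put
\[
C_b:=\Big(\frac{\Delta(b)}{\Delta(e^b)}\Big)^{\beta/2}=\exp\Big(-s_n\,c(L(b))+\frac\beta4\sum_jb_j\Big).
\]
Then for every Borel set $A\subset\R^n$,
\[
C_b\,\PP(\xi\in A)\le\HH_b(x\in A)\le C_b\,\exp\big(2(2-\beta)\,n^{5/3}\|b\|_1^{2/3}\big)\,\PP(\xi\in A).
\]
\end{lemma}

\begin{proof}
By continuity we may assume that the $b_j$ are distinct. The spectra of the upper left corners of a Haar rotated Hermitian matrix form a Markov chain. Its transition density from $\lambda\in\R^m$ to an interlacing $\lambda'\in\R^{m-1}$ is
\begin{equation}\label{eq:DA}
\frac{\Gamma(m\beta/2)}{\Gamma(\beta/2)^m}\,\frac{\Delta(\lambda')}{\Delta(\lambda)^{\beta-1}}\prod_{i,j}|\lambda'_i-\lambda_j|^{\beta/2-1},
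\end{equation}
see Ref.~\cite{Ne} or \cite[Section 4.2]{Fo}. We apply this to $kbk^*$ and to $g^*g=ke^bk^*$, and in the second case we take logarithms of all eigenvalues. This gives two laws on the same set of interlacing arrays $u^n=b,u^{n-1},\ldots,u^1$. Put $S_m=\sum_iu^m_i$ and $S_0=0$. The increments $S_m-S_{m-1}$ form the vector $\xi$ under the first law and the vector $x$ under the second.

Write
\[
|e^s-e^t|=|s-t|\,e^{(s+t)/2+h(s-t)},\qquad h(t):=\log\frac{\sinh(t/2)}{t/2},
\]
and put $H_{m,l}=\sum_{i,j}h(u_i^m-u_j^l)$. By Eq.~\eqref{eq:DA}, with the Jacobian $e^{S_{m-1}}$ included, the logarithm of the ratio of the second transition density to the first is
\[
\frac\beta4\big(mS_{m-1}-(m-1)S_m\big)+\frac\beta4\big(H_{m-1,m-1}-H_{m,m}\big)+\frac{2-\beta}4\,q_m,
\]
where $q_m=H_{m,m}-2H_{m,m-1}+H_{m-1,m-1}$. The sum over $m=2,\ldots,n$ equals
\[
\frac\beta2\sum_{m<n}S_m-\frac\beta4\big((n-1)S_n+H_{n,n}\big)+\frac{2-\beta}4\sum_mq_m .
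\]
The first term cancels the weight in Eq.~\eqref{eq:H}, and the second term is $\log C_b$. It remains to prove that
\begin{equation}\label{eq:qm}
0\le q_m\le6B^{2/3},\qquad B:=n\|b\|_1 .
\end{equation}

Order the rows increasingly, and let $F$ be the distribution function of the signed measure $\tau=\sum_i\delta_{u_i^m}-\sum_i\delta_{u_i^{m-1}}$. By interlacing, $F=1$ on the intervals $[u_i^m,u_i^{m-1})$ and on $[u_m^m,\infty)$, and $F=0$ elsewhere. Since $h(0)=h'(0)=0$, we have $h(t-s)=\iint_{s<v<w<t}h''(w-v)\,dv\,dw$ for $s<t$. Therefore
\[
q_m=\iint h(s-t)\,d\tau(s)\,d\tau(t)=2\iint_{v<w}h''(w-v)\,F(v)\,(1-F(w))\,dv\,dw .
\]
This is non-negative because $h''\ge0$. Moreover
\[
\int_t^\infty h''=\frac1t-\frac1{e^t-1}\le\min\Big(\frac12,\frac1{\sqrt t}\Big).
\]
With $\ell_i=u_i^{m-1}-u_i^m$ we obtain $q_m\le\sum_i\min(\ell_i,4\sqrt{\ell_i})$.

The intervals contained in $[-R,R]$ contribute at most $2R$ to this sum. By interlacing, the number of the other intervals is at most $\#\{j:|b_j|>R\}\le B/R$, and their total length is at most $B$. By the Cauchy--Schwarz inequality they contribute at most $4B/\sqrt R$. The choice $R=B^{2/3}$ gives Eq.~\eqref{eq:qm}.
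\end{proof}

Finally we carry out the integration over the $\kappa_i$ in Lemma~\ref{lem:flags}.

\begin{lemma}[Integration over the Angles]\label{lem:angles}
Let $\mu\in\MM$ with $\int\log_+|z|\,d\mu<\infty$.
\begin{enumerate}[(a)]
\item Let $\lambda>\Sigma(\mu)$ and $\delta_n\to0$. For large $n$, and for all $b$ such that $b_+$ lies in a given uniformly integrable subset of $L^1$,
\[
\PP_b(\dist(\mu_g,\mu)<\delta_n)\le e^{\lambda s_n}\max_d\HH_b\big(\dist(L(e^{\bar x/2}),|\mu|)<\delta_n\big).
\]
\item Let $x_\mu\in L^1$ and $\lambda<\Sigma(\mu)$, and let $U\ni\mu$ be open. There is $\delta>0$ such that, for every $C$, for large $n$ and for all $b$ with $\|b\|_1\le C$,
\[
\PP_b(\mu_g\in U)\ge e^{\lambda s_n}\,\HH_b(\|x-x_\mu\|_1<\delta).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Eq.~\eqref{eq:weyl} we have $\omega\le e^{O(n)}$, and $\log_+|\zeta|$ is uniformly integrable on $\mathcal N$. For every $M>0$,
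\[
s_n^{-1}\log D\le\iint\max(\log|z-z'|,-M)\,dL(\zeta)\,dL(\zeta)+2M/n .
\]
On the event $\dist(L(\zeta),\mu)<\delta_n$ the right-hand side converges uniformly to the same integral for $\mu$. That integral is less than $\lambda$ for large $M$. The map $z\mapsto|z|$ does not increase $\dist$, so the upper bound of Lemma~\ref{lem:flags} gives the claim.

(b) Take $\rho_t$ from Lemma~\ref{lem:smooth}. Choose $\lambda'>\lambda$ and $\delta>0$ such that, for $\|y-x_\mu\|_1\le2\delta$, we have $\Sigma(\mu[y])\ge\lambda'$ and $\mu[y]$ keeps a fixed positive distance from $\MM\setminus U$. For $\beta=1$ we use the block type $(2,\ldots,2)$ or $(2,\ldots,2,1)$. Fix $T$ with $\|x-x_\mu\|_1<\delta$. For large $n$ we then have $\|\bar x-x_\mu\|_1\le2\delta$. Also $\omega\ge e^{-O(n)}$.

For $\beta=2$ the arguments $\phi_i$ of the $\zeta_i$ are independent and uniform. For $\beta=1$ let $t_i,t_i'$ be the singular values of a block $T_i$ of size two. With probability $1/2$ the matrix $\kappa_i$ is a rotation. In that case $\tr B_i=(t_i+t_i')\cos\psi$, with $\psi$ uniform on $(0,\pi)$. The eigenvalues of $B_i$ are $\sqrt{t_it_i'}\,e^{\pm i\phi_i}$ with $\phi_i\in(0,\pi)$ exactly when
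\[
\cos\phi_i=\gamma_i\cos\psi,\qquad\gamma_i:=\frac{t_i+t_i'}{2\sqrt{t_it_i'}}\ge1 .
\]
Thus $\phi_i$ has density at least $\sin\phi_i/(2\pi\gamma_i)$ on $(0,\pi)$. We can diagonalize all $T_i$ by multiplying $T$ on both sides by block diagonal orthogonal matrices. Weyl's inequalities for the resulting triangular matrix give $\prod_i\gamma_i\le e^{n\|b\|_1}$.

Let $\QQ$ be the law under which the $\phi_i$ are independent, and the density of $\phi_i$ is the average of $\rho_t$ over the cells of block $i$. For $\beta=1$ this density is folded onto $(0,\pi)$, and a last block of size one keeps its random sign. Since the $\rho_t$ are bounded,
\[
\E_\kappa\big[D\,1_{\mathcal N}\,1_{\{L(\zeta)\in U\}}\big]\ge e^{-O(n)}\,\E_\QQ\big[e^Y1_{\{L(\zeta)\in U\}}\big].
\]
Here $Y=\log D$ for $\beta=2$, and $Y=\log D+\sum_i\log\sin\phi_i$ for $\beta=1$.

By independence and Chebyshev's inequality, $\QQ(L(\zeta)\in U)\to1$ uniformly in $T$. The last term of Eq.~\eqref{eq:kernel} has a bounded mean as soon as one of the two angles has a bounded density. Hence
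\[
\E_\QQ Y=s_n\Sigma(\mu[\bar x])+O(n).
\]
The error accounts for the pairs within a block, for the sines, and for a possible last block.

Let $Y_0$ be the value of $\log D$ with the last term of Eq.~\eqref{eq:kernel} replaced by $\log2$. It does not depend on the angles, and $Y_0-Y$ is non-negative with mean $O(n^2)$. Therefore
\[
\E_\QQ[Y\mid L(\zeta)\in U]\ge Y_0-\frac{\E_\QQ[Y_0-Y]}{\QQ(L(\zeta)\in U)}\ge\lambda's_n-o(n^2).
\]
Jensen's inequality and the lower bound of Lemma~\ref{lem:flags} complete the proof.
\end{proof}

\section{Main Results}\label{sec:main}

Lemma~\ref{lem:angles} reduces the eigenvalues to the Harish transform, and Lemma~\ref{lem:GN} reduces the latter to the diagonal $\xi$. We apply this chain to prescribed singular values in Subsection~\ref{sub:fixed}, to products in Subsection~\ref{sub:products}, and to the Feinberg--Zee ensembles in Subsection~\ref{sub:FZ}.

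\subsection{Prescribed Singular Values}\label{sub:fixed}

\begin{theorem}[Large Deviations in the Single Ring Model]\label{thm:main}
Let $\beta\in\{1,2\}$, and let $b=b^{(n)}\in\R^n$ satisfy $L(b)\to\nu$ in $\Pone$. Then the empirical eigenvalue measure of the matrix~\eqref{eq:model} satisfies the large deviation principle on $\MM$ with speed $\beta n^2/2$ and good rate function
\[
I_\nu(\mu)=\begin{cases}J_\nu(x_\mu)-\Sigma(\mu)+c(\nu),&x_\mu\in L^1,\\ \infty,&\text{otherwise},\end{cases}
\]
where $J_\nu$ and $c$ are given by Eqs.~\eqref{eq:J} and \eqref{eq:c}.
\end{theorem}

\begin{proof}
By Eq.~\eqref{eq:weyl}, $\mu_g$ stays in a compact set $\{\int\log_+|z|\,d\mu\le C\}$. This gives exponential tightness, and also Eq.~\eqref{eq:UB} for $\mu$ outside this set. Lemma~\ref{lem:GN} and Remark~\ref{rem:c} show that, uniformly in $A$,
\begin{equation}\label{eq:HtoXi}
\HH_b(x\in A)=e^{-s_n(c(\nu)+o(1))}\,\PP(\xi\in A).
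\end{equation}

For the upper bound, let $C_n$ be the set of those $m\in\Pone$ whose image under $s\mapsto e^{s/2}$ lies within $\delta_n$ of $|\mu|$. The only possible limit point of these sets is the law of $x_\mu$, and there is none if $x_\mu\notin L^1$. Lemma~\ref{lem:angles}(a), Eq.~\eqref{eq:HtoXi} and Lemma~\ref{lem:diag}(a) give Eq.~\eqref{eq:UB}.

For the lower bound we may assume $I_\nu(\mu)<\infty$. Then Lemma~\ref{lem:angles}(b), Eq.~\eqref{eq:HtoXi} and Lemma~\ref{lem:diag}(c) give Eq.~\eqref{eq:LB}.
\end{proof}

\begin{remark}[Weyl's Inequalities]
We have $\Lambda(\theta,\nu)\le\int\theta Q_\nu$ for non-decreasing $\theta$. By scaling $\theta$ we see that $I_\nu(\mu)<\infty$ implies $\int_t^1x_\mu\le\int_t^1Q_\nu$ for all $t$, with equality at $t=0$. These are Weyl's inequalities in the limit.
\end{remark}

\begin{examples}[Role of Small Singular Values]\label{ex:small}\
\begin{enumerate}[(a)]
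\item For $b=0$ the rate is $-\Sigma(\mu)$ for measures on the unit circle, and it is infinite otherwise. For $\beta=2$ this is the theorem of Hiai and Petz on Haar unitary matrices~\cite{HP}.
\item For $b=(-\alpha n,0,\ldots,0)$ with $\alpha>0$, the measures $L(b)$ still converge weakly to $\delta_0$. Now $\xi_j=-\alpha n|k_{j1}|^2$, so $\PP(\|\xi+\alpha\|_1<\delta)\ge e^{-O(n)}$. By Lemmas~\ref{lem:GN} and~\ref{lem:angles}(b), the uniform law on the circle of radius $e^{-\alpha/2}$ costs at most $\alpha/2$. Thus weak convergence of $L(b)$ does not suffice in Theorem~\ref{thm:main}.
\end{enumerate}
\end{examples}

\subsection{First Application: Products}\label{sub:products}

The Harish transform turns products into convolutions. So we can treat the eigenvalues of a product without knowing the large deviations of its singular values.

\begin{corollary}[Large Deviations for Products]\label{cor:products}
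Fix $N$. Let $g_1,\ldots,g_N$ be independent matrices of the form~\eqref{eq:model}, with parameters $b^l$ such that $L(b^l)\to\nu_l$ in $\Pone$. Then Theorem~\ref{thm:main} holds for $g=g_1\cdots g_N$, with $c(\nu)$ replaced by $\sum_lc(\nu_l)$ and $J_\nu$ replaced by
\[
J(y):=\sup_{\theta\in L^\infty}\Big\{\int_0^1\theta y\,dt-\sum_l\Lambda(\theta,\nu_l)\Big\}.
\]
\end{corollary}

\begin{proof}
The product is bi-invariant. By Horn's inequalities for products, its vector $b$ is majorized by the sum of the increasingly ordered vectors $b^l$. Hence exponential tightness holds as before, and Lemma~\ref{lem:angles} can be integrated over the law of $b$.

Perform the QR decompositions from right to left, and absorb each factor from $K$ into the next matrix. This writes $T$ as a product of independent triangular matrices which are distributed as those of the $g_l$. So the $x$-marginal of $\HH$ is the convolution of those of the $\HH_{b^l}$. Consequently Eq.~\eqref{eq:HtoXi} holds with $\sum_lc(\nu_l)$ and with $\xi=\xi^1+\cdots+\xi^N$, a sum of independent diagonals.

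This vector is exchangeable, and the proof of Lemma~\ref{lem:diag}(a) applies to it with $J$ in place of $J_\nu$. By independence, Lemma~\ref{lem:diag}(c) holds with the convex function
\[
F(y)=\inf\Big\{\sum_lJ_{\nu_l}(y_l):\ \sum_ly_l=y\Big\},
\]
and hence with its lower semicontinuous envelope $F^{**}$. Lemma~\ref{lem:diag}(b) gives $F^*=\sum_l\Lambda(\cdot,\nu_l)$, so $F^{**}=J$. The proof of Theorem~\ref{thm:main} now applies.
\end{proof}

\subsection{Ensembles with a Potential}\label{sub:FZ}

Let $V:[0,\infty)\to\R$ be continuous with
\begin{equation}\label{eq:growth}
\lim_{a\to\infty}V(a)/a^p\in(0,\infty)\qquad\text{for some }p>0 .
\end{equation}
Under $\PP_V$ the squared singular values $a=e^b$ have the density
\[
Z_n(V)^{-1}\,\Delta(a)^\beta\prod_ja_j^{\beta/2-1}e^{-\beta nV(a_j)/2}.
\]
We recall the classical facts about this log-gas, see Ref.~\cite{BAG} and \cite[Chapter 5]{HP}. The quantity $s_n^{-1}\log Z_n(V)$ converges to $-F_V$, where $F_V$ is the minimum of $\int V\,d\sigma-\Sigma(\sigma)$ over probability measures $\sigma$ on $[0,\infty)$. The measures $L(a)$ satisfy the large deviation principle with speed $s_n$ and rate $\int V\,d\sigma-\Sigma(\sigma)-F_V$. In logarithmic variables this rate is
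\[
E_V(\nu):=\int V(e^s)\,d\nu(s)-\iint\log|e^s-e^t|\,d\nu(s)\,d\nu(t)-F_V .
\]
The same facts hold for the gas confined to a compact subinterval of $(0,\infty)$. They imply that, for compactly supported $\nu$ and $\delta>0$,
\begin{equation}\label{eq:svLB}
\liminf s_n^{-1}\log\PP_V\big(W_1(L(b),\nu)<\delta\big)\ge-E_V(\nu).
\end{equation}

The measures $L(b)$ are not exponentially tight in $\Pone$, and the effect of Example~\ref{ex:small}(b) does occur. It is the reason for the inequality $y\ge x_\mu$ in the following theorem.

\begin{theorem}[Large Deviations for Feinberg--Zee Ensembles]\label{thm:FZ}
Let $\beta\in\{1,2\}$, and let $V$ be continuous and satisfy Eq.~\eqref{eq:growth}. Define
\[
W_V(\mu):=\inf\big\{E_V(\nu)+c(\nu)+J_\nu(y):\ \nu\in\Pone,\ y\in L^1,\ y\ge x_\mu\big\}.
\]
Then the empirical eigenvalue measure of the ensemble~\eqref{eq:FZ} satisfies the large deviation principle on $\MM$ with speed $\beta n^2/2$. The good rate function is
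\[
I_V(\mu)=W_V(\mu)-\Sigma(\mu)
\]
if $\int|z|^{2p}\,d\mu<\infty$ and $\Sigma(\mu)>-\infty$, and $I_V(\mu)=\infty$ otherwise.
\end{theorem}

\begin{proof}
After adding a constant we may assume $V\ge0$.

\emph{Exponential tightness.} By Chebyshev's inequality,
\begin{equation}\label{eq:tight}
\PP_V(\tr V(g^*g)>Mn)\le e^{-s_nM/2}\,\frac{Z_n(V/2)}{Z_n(V)}\le e^{-s_n(M/2-C)} .
\end{equation}
On the complementary event, Eqs.~\eqref{eq:weyl} and \eqref{eq:growth} bound $\int|z|^{2p}\,d\mu_g$ by a constant depending on $M$. This gives exponential tightness, and also Eq.~\eqref{eq:UB} when $\int|z|^{2p}\,d\mu=\infty$.

\emph{Upper bound.} Let $\int|z|^{2p}\,d\mu<\infty$, $\lambda>\Sigma(\mu)$ and $\delta_n\to0$. Integrate Lemma~\ref{lem:angles}(a) over $b$. For a suitable block type, depending on $n$, we get
\begin{equation}\label{eq:FZ1}
\PP_V\big(\dist(\mu_g,\mu)<\delta_n,\ \tr V(g^*g)\le Mn\big)\le2^ne^{\lambda s_n}\,\HH_V(\mathcal S_n).
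\end{equation}
Here $\mathcal S_n$ is the set of all $T$ with $\tr V(T^*T)\le Mn$ and $\dist(L(e^{\bar x/2}),|\mu|)<\delta_n$.

Given $\varepsilon\in(0,1)$, choose $\eta>0$ such that $V(t'^2)\le(1+\varepsilon)V(t^2)+\varepsilon$ whenever $t,t'\ge0$ and $|t-t'|\le\eta$. The translation $T\mapsto T+\eta\mathbf 1_n$ preserves Lebesgue measure, increases each $r_j$, and moves each singular value by at most $\eta$. So Eq.~\eqref{eq:Hdens} gives
\begin{equation}\label{eq:FZ2}
\HH_V(\mathcal S_n)\le e^{\varepsilon(M+1)s_n}\,\HH_V(\mathcal S_n+\eta\mathbf 1_n).
\end{equation}

On the translated set we have $\sum_jb_j=\sum_jx_j\ge2n\log\eta$ and $\sum_je^{pb_j}=O(n)$. Hence $L(b)$ lies in a weakly compact set
\[
\mathcal K=\Big\{\nu:\ \int(|s|+e^{ps})\,d\nu\le C'\Big\}.
\]
Moreover $x$ lies in the increasing set
\[
\Gamma_n=\big\{v\in\R^n:\ \dist(L(e^{u/2}),|\mu|)<\delta_n\text{ for some }u\le\bar v\big\}.
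\]

Consider any sequence $b$ with $L(b)\in\mathcal K$ and $L(b)\to\nu$ weakly. If $R_n\to\infty$ slowly enough, then $b'=\max(b,-R_n)$ satisfies $L(b')\to\nu$ in $\Pone$. The diagonal $\xi'$ of $kb'k^*$ dominates $\xi$, so $\xi\in\Gamma_n$ implies $\xi'\in\Gamma_n$. Every limit point $m$ of measures $L(\bar v)$ with $v\in\Gamma_n$ satisfies $Q_m\ge x_\mu$. We apply Lemma~\ref{lem:GN} and Remark~\ref{rem:c} to $b$, and Lemma~\ref{lem:diag}(a) to $b'$. This gives
\[
\limsup s_n^{-1}\log\HH_b(x\in\Gamma_n)\le-c(\nu)-\inf_{y\ge x_\mu}J_\nu(y).
\]

The sequence was arbitrary. So this bound holds, up to any given error, uniformly for $L(b)$ in a small neighbourhood of $\nu$ in $\mathcal K$. The probability of such a neighbourhood is controlled by $E_V(\nu)$. Covering $\mathcal K$ by finitely many of these neighbourhoods, we obtain
\begin{equation}\label{eq:FZ3}
\limsup s_n^{-1}\log\HH_V(\mathcal S_n+\eta\mathbf 1_n)\le-W_V(\mu).
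\end{equation}
The left-hand side is also less than $+\infty$, because $c$ is bounded on $\mathcal K$. Now combine Eqs.~\eqref{eq:tight}--\eqref{eq:FZ3}, and let $\lambda\downarrow\Sigma(\mu)$, then $\varepsilon\to0$, then $M\to\infty$. This proves Eq.~\eqref{eq:UB}, including the case $\Sigma(\mu)=-\infty$.

\emph{Lower bound.} Let $\int|z|^{2p}\,d\mu<\infty$ and $\lambda<\Sigma(\mu)$, and let $U\ni\mu$ be open. Fix $\nu\in\Pone$ and $y\ge x_\mu$ with $E_V(\nu)+J_\nu(y)<\infty$. We may take $y$ non-decreasing. It suffices to show that
\begin{equation}\label{eq:goal}
\liminf s_n^{-1}\log\PP_V(\mu_g\in U)\ge\lambda-E_V(\nu)-c(\nu)-J_\nu(y).
\end{equation}

We first reduce to the case $x_\mu\in L^1$. Represent $\mu$ as the law of $e^{x_\mu(t)/2+i\phi}$. For $t<t_0$, replace $x_\mu(t)$ by $\min(y(t),x_\mu(t_0))$ and make $\phi$ uniform. The new quantile function is integrable and lies between $x_\mu$ and $y$. If a pair of points contains a modified one, the angular mean of $\log|z-z'|$ is the logarithm of the larger new modulus. This is at least the old value of $\log|z-z'|$ minus $\log2$. So $\Sigma$ drops by at most $2t_0\log2$. For small $t_0$ the new measure still lies in $U$ and has $\Sigma>\lambda$.

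We may therefore take $\delta$ from Lemma~\ref{lem:angles}(b). Let $\varepsilon>0$. Conditioning $\nu$ on a large interval $[-R,R]$ gives a measure $\nu'$ with
\[
W_1(\nu,\nu')<\delta/4,\qquad E_V(\nu')+c(\nu')<E_V(\nu)+c(\nu)+\varepsilon .
\]
Choose a bounded function $w\ge0$ with $\|y-x_\mu-w\|_1<\delta/4$ and $\alpha:=\int w>0$. We shall lower the diagonal by $w$ with the help of a small fraction of very small singular values.

For small $\eta>0$ let $\nu''$ be the translate of $\nu'$ by $-\alpha/\eta$, and put $\nu_\eta=(1-\eta)\nu'+\eta\nu''$. By Remark~\ref{rem:c}, $c(\nu_\eta)\to c(\nu')$ as $\eta\to0$. Also $E_V(\nu_\eta)\to E_V(\nu')$. Indeed, the interaction between the two parts is $O(\eta)$, and the translation changes the self-interaction of the second part by $\eta^2\alpha/\eta$.

We claim that, for small $\eta$ and every sequence $b$ with $L(b)\to\nu_\eta$ in $\Pone$,
\begin{equation}\label{eq:steer}
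\liminf s_n^{-1}\log\PP(\|\xi-x_\mu\|_1<\delta)\ge-J_\nu(y)-2\eta\log(12/\eta^2).
\end{equation}
Up to a permutation and an error $o(1)$ in $\|\cdot\|_1$, we can write $b=b^0-(\alpha/\eta)\Pi$. Here $|b^0_j|\le R$, $L(b^0)\to\nu'$, and $\Pi$ is a coordinate projection of rank $l=\lfloor\eta n\rfloor$. For large $n$, the vectors $b^0$ lie within $\delta/4$ of a sequence whose laws converge to $\nu$ in $\Pone$. So Lemma~\ref{lem:diag}(c) gives
\begin{equation}\label{eq:event1}
\PP\big(\|\diag(kb^0k^*)-y\|_1<\delta/2\big)\ge e^{-s_n(J_\nu(y)+o(1))}.
\end{equation}

Let $w_j$ be the cell averages of $w$, and assume $\eta\|w\|_\infty\le\alpha$. By the Schur--Horn theorem there is a real orthogonal projection $P_0$ of rank $l$ with diagonal entries $lw_j/(n\alpha)$. Let $P$ be a uniformly distributed projection of rank $l$, independent of $k$. The operator norm unit ball of $n\times l$ matrices has a $t$-net of size at most $(3/t)^{\beta ln}$. Hence the projections of rank $l$ are covered by that many sets of diameter at most $4t$. By homogeneity,
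\begin{equation}\label{eq:event2}
\PP(\|P-P_0\|\le\eta^2)\ge(\eta^2/12)^{\beta ln}.
\end{equation}

Choose $u\in K$, as a measurable function of $k\Pi k^*$ and $P$, such that $uk\Pi k^*u^*=P$ and $u$ fixes every vector orthogonal to both ranges. Put $k'=uk$. Given $P$, we have $k'\Pi k'^*=P$, and the law of $k'$ is invariant under right multiplication by the stabilizer of $\Pi$. Therefore $k'$ is Haar distributed.

The matrix $k'b^0k'^*-kb^0k^*$ has rank at most $4l$ and norm at most $2R$. So its diagonal has $\|\cdot\|_1$-norm at most $8R\eta$. On the intersection of the independent events in Eqs.~\eqref{eq:event1} and \eqref{eq:event2} we thus have
\[
\|\diag(k'bk'^*)-x_\mu\|_1\le\delta/2+8R\eta+\alpha\eta+\delta/4+o(1)<\delta
\]
if $\eta$ is small. This proves Eq.~\eqref{eq:steer}.

Finally, use Eq.~\eqref{eq:svLB} for $\nu_\eta$, with radii tending to zero slowly. Conditionally on $b$, apply Lemma~\ref{lem:angles}(b), Lemma~\ref{lem:GN} and Eq.~\eqref{eq:steer}. The left-hand side of Eq.~\eqref{eq:goal} is then at least
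\[
\lambda-E_V(\nu_\eta)-c(\nu_\eta)-J_\nu(y)-2\eta\log(12/\eta^2).
\]
Letting $\eta\to0$ and $\varepsilon\to0$ completes the proof.
\end{proof}

\begin{remark}[Gaussian Case]
For $V(a)=a$, Eq.~\eqref{eq:ginibre} and the uniqueness of rate functions show that $W_V(\mu)=\int|z|^2\,d\mu-3/4$ whenever this integral and $\Sigma(\mu)$ are finite. For general $V$, the functional $W_V$ takes the place of the confining potential of the Coulomb gas. It depends only on the law of $|z|$.
\end{remark}

\section{Implications for the Single Ring Theorem}\label{sec:ring}

Let $\mu^\circ$ be the average of $\mu$ over all rotations. For $x_\mu\in L^1$, Eq.~\eqref{eq:angular} splits the rate function into two non-negative parts,
\begin{equation}\label{eq:split}
I_\nu(\mu)=I_\nu(\mu^\circ)+\mathcal A(\mu).
\end{equation}
So the cost of breaking the rotation symmetry is explicit and does not depend on the singular values.

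We now find the zero of $I_\nu$. For $0<\tau<1$ let $w_\tau>0$ be the solution of
\[
\int\frac{w_\tau e^s}{1+w_\tau e^s}\,d\nu(s)=\tau .
\]
The \emph{Haagerup--Larsen measure} $\mu_\nu$ is the rotation invariant measure with
\begin{equation}\label{eq:HL}
\exp x_{\mu_\nu}(1-\tau)=\frac{\tau}{(1-\tau)\,w_\tau},
\end{equation}
see Refs.~\cite{HL,HS}. The right-hand side equals $1/S(-\tau)$, where $S$ is the $S$-transform of the law of $e^s$. The link between the $S$-transform and principal minors, which appears in the proof below, is familiar from the theory of Lyapunov exponents~\cite{Ka}.

\begin{theorem}[Zero of the Rate Function]\label{thm:zero}
For every $\nu\in\Pone$, the only zero of $I_\nu$ is $\mu_\nu$. Consequently, in the setting of Theorem~\ref{thm:main}, for every $\varepsilon>0$ there is $\gamma>0$ such that
\[
\PP_b(\dist(\mu_g,\mu_\nu)\ge\varepsilon)\le e^{-\gamma n^2}
\]
for all large $n$.
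\end{theorem}

\begin{proof}
The rate function is good and has infimum zero, so it has a zero $\mu$. By Eq.~\eqref{eq:split}, $\mu$ is rotation invariant. Thus $J_\nu(x_\mu)=\int t\,x_\mu(t)\,dt-c(\nu)$. Insert $\theta_u(t)=t+u1_{\{t>1-\tau\}}$ into Eq.~\eqref{eq:J}. This gives
\begin{equation}\label{eq:subgrad}
u\int_{1-\tau}^1x_\mu\,dt\le\Lambda(\theta_u,\nu)-c(\nu)\qquad\text{for all }u\in\R .
\end{equation}

The right-hand side does not depend on $\beta$, and we evaluate it for $\beta=2$. Let $l=\lfloor\tau n\rfloor$, and let $X=x_1+\cdots+x_l$ be the logarithm of the leading $l\times l$ minor of $ke^bk^*$. Integrate $\exp(\sum_j(n-j)x_j+unX)$ against the identity of Lemma~\ref{lem:GN}. We obtain
\begin{equation}\label{eq:laplace}
\Lambda(\theta_u,\nu)-c(\nu)=\lim n^{-2}\log\E\,e^{unX}.
\end{equation}

Suppose first that $b$ is uniformly bounded. Then $X$ is $O(\sqrt n)$-Lipschitz in $k$ for the Hilbert--Schmidt metric. Haar measure on ${\rm U}(n)$ satisfies a logarithmic Sobolev inequality with constant $O(1/n)$, see Ref.~\cite{MM}. Hence $\log\E e^{vX}=v\,\E X+O(v^2)$, uniformly in $v$ and $n$. We use this for $v=un$ and for $v=1$.

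By symmetry, $\E e^X=e_l(e^b)/\binom nl$, where $e_l$ is the elementary symmetric polynomial. The number $w^le_l(e^b)/\prod_j(1+we^{b_j})$ is the probability that a sum of independent Bernoulli variables equals $l$. If $w$ is chosen such that the mean of this sum is $l$, then $l$ is its mode~\cite{Da}. So this probability lies in $[1/(n+1),1]$. It follows that $n^{-1}\log\E e^X$ converges to
\[
\ell_\nu(\tau):=\inf_{w>0}\Big\{\int\log(1+we^s)\,d\nu(s)-\tau\log w\Big\}+\tau\log\tau+(1-\tau)\log(1-\tau).
\]
Therefore the limit~\eqref{eq:laplace} equals $u\,\ell_\nu(\tau)+O(u^2)$.

For general $\nu$, note that $\partial X/\partial b_j\in[0,1]$, and that $\ell_\nu(\tau)$ is $1$-Lipschitz in $\nu$ for $W_1$. Clipping $b$ to $[-R,R]$ thus changes both quantities by at most $|u|\varepsilon_R$, where $\varepsilon_R\to0$ as $R\to\infty$. So the limit~\eqref{eq:laplace} equals $u\,\ell_\nu(\tau)+o(u)$ as $u\to0$.

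Taking both signs of $u$ in Eq.~\eqref{eq:subgrad}, we find $\int_{1-\tau}^1x_\mu\,dt=\ell_\nu(\tau)$. The infimum defining $\ell_\nu(\tau)$ is attained at $w_\tau$, and differentiation in $\tau$ gives Eq.~\eqref{eq:HL}. The last statement follows from the large deviation upper bound, since a good rate function attains its infimum on every non-empty closed set.
\end{proof}

\section{Conclusions and Outlook}\label{sec:concl}

We have proved large deviation principles for the eigenvalues of real and complex matrices with prescribed singular values, of their products, and of the Feinberg--Zee ensembles. In each case the angles of the eigenvalues contribute the energy of a Coulomb gas, and the dependence on the ensemble enters through the moduli alone. Although there is no Gelfand--Na\u{\i}mark formula for real matrices, they have the same rate function as complex ones, on conjugation invariant measures and at half the speed.

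Several questions remain. Our rate functions are variational, like the limit $\Lambda$ of the spherical integral, and we have no closed form for them in general. We have not treated quaternion matrices. Events such as an atypical spectral radius are not determined by the weak topology, and they would require Lemma~\ref{lem:diag} with constraints on every single entry. Finally, our method uses bi-invariance throughout. The large deviations for the sum of a deterministic matrix and a bi-invariant one seem to need a different idea.

\end{document}
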